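\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sharp rates of mixing]{Sharp rates of mixing for locally Hamiltonian flows with degenerate saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every locally Hamiltonian flow on a compact surface of any genus is polynomially mixing on each minimal component containing a degenerate saddle. If the largest multiplicity $m$ of its saddles is at least $6$, the exact mixing exponent for smooth observables is
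$\frac2m\min\{1,(m-2)(1-\nu_2)\}$, where $\nu_2$ is the second Lyapunov exponent of the Kontsevich--Zorich cocycle. For individual observables, we show that the rates slower than $t^{-(m-2)/(2m)}$ are governed by the invariant distributions appearing in the deviation spectrum of Forni, Bufetov and Fr\k{a}czek--Kim.
\end{abstract}
\maketitle

\section{Introduction}

Let $\psi_\R=(\psi_t)_{t\in\R}$ be a smooth flow on a closed oriented surface $M$ preserving a smooth area measure $\mu$, that is, a \emph{locally Hamiltonian flow}. We work in the setting of Fr\k{a}czek and Kim \cite{FK}. There are finitely many fixed points, and each is a center or a saddle. Around a saddle $\sigma$ of \emph{multiplicity} $m_\sigma\ge2$ there is a complex coordinate $z$ in which the Hamiltonian is $\Im z^{m_\sigma}$ and $\mu$ has a smooth positive density $V$. The saddle is \emph{simple} if $m_\sigma=2$ and \emph{degenerate} otherwise. ``Almost every flow'' refers to the Lebesgue measure on the relative periods of the closed $1$-form defining the flow.

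Let $M'$ be a minimal component, of genus $g\ge1$, and put
\[
m:=\max\{m_\sigma:\sigma\in M'\},\qquad a:=\frac{m-2}{m}.
\]
We assume throughout that $m\ge3$. An \emph{observable} is a real function $f\in C^\infty(M)$ with $\int_{M'}f\,d\mu=0$. We study the decay of the correlations
\[
C_{f,h}(t):=\int_{M'}f\circ\psi_t\cdot h\,d\mu .
\]
The \emph{mixing exponent} $\gamma$ is the supremum of the numbers $s$ such that $C_{f,h}(t)=O(t^{-s})$ for all observables $f,h$.

Kochergin \cite{Ko1} discovered in 1975 that degenerate saddles produce mixing, and he later posed the problem of its rate \cite{Ko2}. On the torus, polynomial upper bounds were obtained by Fayad \cite{Fa} and by Kanigowski and Ravotti \cite[\S11.3]{KR}. For very degenerate fixed points on the torus, Fayad, Forni and Kanigowski \cite{FFK} proved that correlations of suitable coboundaries are square integrable. For flows with only simple saddles, the known upper and lower bounds are different powers of $\log t$, see Ravotti \cite{Ra} and Lorenzo-Laguno \cite{LL}. These works give neither a polynomial rate in higher genus nor an exact exponent.

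Birkhoff integrals are much better understood. By the work of Forni \cite{Fo}, Bufetov \cite{Bu}, Fr\k{a}czek--Ulcigrai \cite{FrU} and Fr\k{a}czek--Kim \cite{FK}, their growth is governed by two families of invariant distributions. The first consists of Forni's distributions $D_1,\dots,D_g$, attached to the Kontsevich--Zorich exponents $1=\nu_1>\dots>\nu_g>0$. The second consists of derivatives at the degenerate saddles. For an observable $f$ let
\begin{align*}
\nu(f)&:=\max\{\nu_i:D_i(f)\ne0\},\\
k(f)&:=\min\{j\ge0:f^{(j)}(\sigma)\neq0\text{ for a degenerate saddle }\sigma\in M'\},
\end{align*}
where $\max\emptyset=0$ and $\min\emptyset=\infty$. If $g=1$ we set $\nu_2=0$. We show that the same data govern the rate of mixing.

\begin{theorem}\label{thm:A}
For almost every locally Hamiltonian flow and every minimal component with $m\geq 3$,
\begin{equation}\label{eq:A}
\gamma\ge\min\Big\{\frac a2,\ \frac2m,\ 2a(1-\nu_2)\Big\}>0 .
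\end{equation}
Moreover, $\gamma\le 2/m$ if $m\ge5$, and $\gamma\le2a(1-\nu_2)$ if $g\ge2$. Consequently, if $m\ge6$ or $\nu_2\ge3/4$, then
\begin{equation}\label{eq:exact}
\gamma=\frac2m\,\min\big\{1,\ (m-2)(1-\nu_2)\big\}.
\end{equation}
\end{theorem}

This follows from a result on individual observables, which is a counterpart of the deviation spectrum for correlations. Put
\[
\gamma_*(f):=\min\Big\{2a\big(1-\nu(f)\big),\ \frac{2k(f)+2}{m}\Big\},\qquad
\gamma_0(f):=\min\Big\{\gamma_*(f),\frac a2\Big\}.
\]

\begin{theorem}\label{thm:B}
For almost every locally Hamiltonian flow, every minimal component with $m\ge3$ and all observables $f,h$ the following hold.

(i) For every $\vep>0$ we have $C_{f,h}(t)=O\big(t^{-(\gamma_0(f)+\gamma_0(h))/2+\vep}\big)$.

(ii) Suppose that $\gamma_*(f)<a$, and that $k(f)$ is infinite or is attained at a saddle of multiplicity $m$. Then
\begin{equation}\label{eq:B}
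\limsup_{t\to\infty}\frac{\log|C_{f,f}(t)|}{\log t}\ge-\gamma_*(f),
\end{equation}
with equality whenever $\gamma_*(f)\le a/2$.
\end{theorem}

The condition on $k(f)$ is automatic when all degenerate saddles have the same multiplicity. In that case Theorem~\ref{thm:B} determines the decay exponent of every autocorrelation, down to the threshold $t^{-a/2}$.

The points which stay near a saddle of multiplicity $m$ for time $t$ have measure of order $t^{-2/(m-2)}$. The rate \eqref{eq:exact} is strictly slower. It comes from recurrence: there are times $t$ at which the flow reproduces the fluctuations of Birkhoff averages of length $t^a$.

Both terms in \eqref{eq:exact} occur. In genus two $\nu_2\le1/2$ by \cite{Ba}. For the hyperelliptic component $\mathcal H^{hyp}(g-1,g-1)$ one has $m=g$ and $\nu_2\ge1-1/g$, by \cite{Yu} and \cite[\S5]{EKMZ}. Hence Theorem~\ref{thm:A} gives the following.

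\begin{corollary}
If $g\le2$ and $m\ge6$, then almost surely $\gamma=2/m$. For $g\ge4$ and almost every minimal flow whose orbit foliation is of type $\mathcal H^{hyp}(g-1,g-1)$, we have $\gamma=2(1-2/g)(1-\nu_2)$.
\end{corollary}

We do not determine $\gamma$ when $m\in\{3,4,5\}$ and $\nu_2<3/4$. There we obtain $\gamma\ge a/2$, with no matching bound.

\subsection{Methods and outline}
Mixing is caused by the shear of transversal arcs \cite{Ko1,Fa}. After time $t$, an arc of length $1/t$ is stretched along the flow over a time interval of length about $t^a$, and it is folded once. We estimate the integral of a coboundary over such an arc by integration by parts, a device used in \cite{FoU,FFK}. The fold produces the factor $t^{-a/2}$.

A general observable is a coboundary plus an ergodic average; coboundary estimates and decay of averages were already combined in \cite{KR}. A single splitting is too crude for a sharp result. We therefore split at every dyadic scale $S$, cutting the observable off at flat distance $1/S$ from the saddles and averaging over $S$ returns. The deviation theorem of \cite{FK} controls the pieces. Each pair of pieces is estimated once forward and once backward in time, and we take the geometric mean.

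The lower bounds use rigid Rokhlin towers, which go back to Veech \cite{Ve}. On a tower of height $q$ the flow closes up with a time error of order $q^a$, which longer averages do not see. This yields the exponents $2a(1-\nu_i)$.

For the exponents $(2k+2)/m$ we work near the critical point of the return time. Thin towers of weak stretching also appear in \cite{FFK}, as an obstacle to upper bounds, and convexity is used for logarithmic lower bounds in \cite{LL}. In our situation a fraction $K^{-1/2}$ of the tower returns on time for $K$ consecutive turns. Since $K^{-1/2}\gg K^{-1}$, this forces a large correlation.

\subsection{Structure of the paper}
In \S\ref{sec:pre} we state the deviation theorem and introduce coordinates. The Diophantine condition is formulated in \S\ref{sec:DC}. Truncated observables are studied in \S\ref{sec:trunc}. Upper and lower bounds are proved in \S\ref{sec:up} and \S\ref{sec:low}, and the main theorems are deduced in \S\ref{sec:proof}. Appendix~\ref{sec:app} shows that the Diophantine condition has full measure.

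\section{Preliminary materials}\label{sec:pre}

We write $A\lesssim B$ for $A\le CB$. Constants may depend on the flow, the observables and the small exponents $\vep$. Norms $\|\cdot\|_p$ and products $\langle\cdot,\cdot\rangle$ refer to $(M',\mu)$. The generator of the flow is denoted by $X$.

\subsection{The deviation spectrum}
The \emph{growth exponent} of a family of functions $(F_S)_{S>0}$ is $\limsup_{S\to\infty}\log\|F_S\|_1/\log S$.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{FK}}]\label{thm:FK}
For almost every flow and every $f\in C^\infty(M)$, on $M'$ we have
\begin{multline*}
\int_0^Sf\circ\psi_s\,ds=\sum_{\sigma\in M'}\sum_{|\alpha|<m_\sigma-2}\partial^\alpha(fV)(\sigma)\,c_{\sigma,\alpha}(S,\cdot)\\
+\sum_{i=1}^gD_i(f)\,u_i(S,\cdot)+err(f,S,\cdot).
\end{multline*}
The cocycles $c_{\sigma,\alpha}$ and $u_i$ do not depend on $f$. The growth exponent of $c_{\sigma,\alpha}$ is at most $1-(2+|\alpha|)/m_\sigma$, that of $u_i$ equals $\nu_i$, and that of $err$ is at most $0$. Each $u_i$ is the Birkhoff integral of a smooth function $F_i$ vanishing near all fixed points.
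\end{theorem}

Integrating over $M'$, dividing by $S$ and comparing with $f=1$, we see that $D_1$ is a multiple of the mean. Hence $\nu(f)\le\nu_2$ for every observable.

\subsection{Flat coordinates}
Let $I$ be a transversal arc in the interior of $M'$, parametrized by the local Hamiltonian. The first return map $T$ is an interval exchange transformation (IET) of intervals $I_\alpha$. A property of almost every IET holds for a return map of almost every flow, see \cite[\S2.3]{FK}. Let $\Delta(x)$ be the distance from $x$ to the set $End(T)$ of endpoints of the $I_\alpha$. Birkhoff sums under $T$ are denoted by $\varphi^{(n)}$.

A saddle connection between distinct saddles has zero relative period. So for almost every flow all saddle connections are loops, which we assume.

\begin{lemma}\label{lem:coord}
Up to a null set, $M'$ can be identified with the disjoint union of the rectangles $R_\alpha=\overline{I_\alpha}\times[0,1]$, with $(x,1)\sim(Tx,0)$, so that the following holds for a finite set $\Sigma$ of points on their vertical sides.

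(a) The identification is smooth on $R_\alpha\setminus\Sigma$. There $X=\tau^{-1}\partial_y$ and $d\mu=\tau\,dx\,dy$, with $\tau\ge\tau_0>0$ smooth. Near $y=0$ and $y=1$ we have $\tau=1$.

(b) Every $P=(x_P,y_P)\in\Sigma$ corresponds to a saddle $\sigma$, and near $P$ we have $z^{m_\sigma}=(y-y_P)+i(x-x_P)$.

(c) Every saddle in $M'$ corresponds to a point on a left side and to a point on a right side.
\end{lemma}

\begin{proof}
Extend $x$ to the strip of first return orbits over $I_\alpha$ as a first integral. As $x$ tends to an end of $I_\alpha$, these orbits converge to a finite chain of orbit segments joined at saddles. At each saddle of the chain the strip runs through a hyperbolic sector. The map $z^{m_\sigma}$ sends this sector onto a half-disc, with $\Im z^{m_\sigma}=x-\mathrm{const}$ and with $\Re z^{m_\sigma}$ increasing along orbits.

Choose increasing values $y_P\in(0,1)$ along each chain, and define $y$ near the saddles by (b). Near the bottom and the top define $y$ by the flow time. Interpolate increasingly along orbits, and glue the constructions at the two sides by a partition of unity in $x$. Since $d\mu=dx\,dt$, this gives (a) and (b).

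If all sectors of $\sigma$ lying in $M'$ were bounded by saddle loops, the nearby orbits in $M'$ would be closed. So $\sigma$ has a separatrix in the interior of $M'$, and the two sectors adjacent to it give (c).
\end{proof}

Fix a small $r_0>0$ such that the half-discs of radius $r_0$ around $\Sigma$ are disjoint, satisfy (b), and stay away from $y=0,1$. On $R_\alpha$ put $r:=\min\{r_0,\dist(\cdot,\Sigma\cap R_\alpha)\}$. On the half-disc around $P$, a change of variables gives
\begin{equation}\label{eq:tau}
\tau=m_\sigma^{-2}V(z)\,r^{-1-a_P},\qquad a_P:=1-2/m_\sigma\le a .
\end{equation}
Hence
\begin{equation}\label{eq:tau2}
|\tau_x|\lesssim\tau/r,\qquad\int_0^1|\partial_x^j\tau(x,y)|\,dy\lesssim\Delta(x)^{-a-j}\quad(j=0,1,2).
\end{equation}

We allow all $y\in\R$, identifying $(x,y+1)$ with $(Tx,y)$. An orbit segment is then a vertical segment $\Gamma$, and we only consider segments avoiding the vertical sides. It has a \emph{height} $|\Gamma|$ and a \emph{duration} $\int_\Gamma\tau\,dy\ge\tau_0|\Gamma|$. For a function $w$ on $M'$ put $\varphi_w(x):=\int_0^1w\tau\,dy$, so that $\varphi_1$ is the roof function.

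\subsection{Passages near saddles}
A \emph{passage} $\pi$ of $\Gamma$ is a crossing of the level $y_P$ in the rectangle containing a point $P\in\Sigma$. We write $d_\pi$ for the distance to $P$ at that moment, $a_\pi:=a_P$ and $a'_\pi:=\max\{a_\pi,1/3\}\le a$.

\begin{lemma}\label{lem:pass}
If $\Gamma$ makes $n$ visits to the rectangles and $r\ge\rho$ at both its ends, then
\begin{align}
\int_\Gamma\tau\,dy&\lesssim n+\rho^{-a}+\sum_\pi d_\pi^{-a'_\pi},\label{eq:p0}\\
\int_\Gamma|\tau_x|\,dy&\lesssim n+\rho^{-1-a}+\sum_\pi d_\pi^{-1-a_\pi},\label{eq:p1}\\
\int_\Gamma\tau_{xx}\,dy&\ge c\sum_\pi d_\pi^{-2-a_\pi}-C(n+\rho^{-2-a}).\label{eq:p2}
\end{align}
\end{lemma}

\begin{proof}
Outside the half-discs the integrands are bounded. If $\Gamma$ ends inside a half-disc, complete the crossing when it contains a passage and delete it otherwise. This changes the integrals of $\partial_x^j\tau$ and $|\partial_x^j\tau|$ by $O(\rho^{-j-a})$. So it suffices to consider a complete crossing at distance $d$ from $P$.

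The first two bounds follow from \eqref{eq:tau}; the logarithm arising for $a_P=0$ is $O(d^{-1/3})$. By homogeneity,
\[
\int_\R\partial_d^2(d^2+y^2)^{-(1+a_P)/2}\,dy=c_P\,d^{-2-a_P}.
\]
If $a_P>0$, the left side is the second derivative of a positive multiple of $d^{-a_P}$, so $c_P>0$. If $a_P=0$, direct integration gives $c_P=2$. Restricting to the half-disc costs $O(1)$. The derivatives of order $j\le 2$ of $V(z)-V(0)$ are $O(r^{1/m_\sigma-j})$, so replacing $V(z)$ by $V(0)$ costs $O(d^{-2-a_P+1/m_\sigma})$. This proves \eqref{eq:p2}.
\end{proof}

\section{Diophantine conditions on IETs}\label{sec:DC}

A \emph{tower} of height $q$ is a family of disjoint intervals $T^iJ$, $0\le i<q$, called \emph{floors}, each contained in some $I_\alpha$. It is \emph{$\delta$-rigid} if $T^q$ translates $J$ by a number $\eta$ with $|\eta|\le\delta|J|$, and every component of the complement of the floors has length at most $\delta|J|$. These components are called \emph{gaps}.

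\begin{definition}
An IET satisfies the \emph{Tower Diophantine Condition} (TDC) if for all $\vep,\delta>0$ there is $C>0$ such that:
\begin{itemize}
\item[(D1)] for every $n\ge1$, the interval $I$ splits into towers of height at least $n$ whose floors have lengths in $[C^{-1}n^{-1-\vep},Cn^{-1}]$;
\item[(D2)] every orbit of length $n$ meets every subinterval of length $Cn^{-1+\vep}$;
\item[(D3)] there are $\delta$-rigid towers of heights $q_j\to\infty$ with $\log q_{j+1}/\log q_j\to1$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:TDC}
The TDC holds for a set of IETs of full Lebesgue measure.
\end{theorem}

The proof is given in Appendix~\ref{sec:app}. From now on $T$ satisfies the TDC and the flow satisfies Theorem~\ref{thm:FK}.

An orbit of length $n$ visits each floor in (D1) at most once. Hence for every $x$ and every interval $E$,
\begin{equation}\label{eq:count}
\#\{0\le i<n:T^ix\in E\}\lesssim1+n^{1+\vep}|E| .
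\end{equation}
Summing over dyadic values of $\Delta$ we get, for $0<\ell\le1$ and fixed $s>0$ with $s\ne1$,
\begin{equation}\label{eq:sum}
\sum_{0\le i<n}\max\{\Delta(T^ix),\ell\}^{-s}\lesssim\ell^{-s}+n^{1+\vep}\max\{1,\ell^{1-s}\}.
\end{equation}

\section{Birkhoff integrals of truncated observables}\label{sec:trunc}

Fix an observable $f$. If $k(f)<m-2$, let $b:=a-k(f)/m>0$. Otherwise let $b$ be any number in $(0,1/3)$, smaller than $\nu(f)$ if $\nu(f)>0$. Put
\[
\beta:=\max\{\nu(f),b\}<1,\qquad\theta:=1+a-2b .
\]
In the first case $\theta=(2k(f)+2)/m$. In the second, both $\theta$ and $(2k(f)+2)/m$ exceed $a$. Note that
\begin{equation}\label{eq:alg}
\theta<a\iff b>\tfrac12,\qquad 2a(1-b)-\theta=(1-a)(2b-1).
\end{equation}
By Theorem~\ref{thm:FK}, the growth exponent of $\int_0^Sf\circ\psi_s\,ds$ is at most $\beta$, with equality if $\nu(f)>b$.

Choose a smooth $\zeta:[0,\infty)\to[0,1]$ vanishing on $[0,3]$ and equal to $1$ on $[4,\infty)$. Fix a power of two $S_0>4/r_0$. For real $S\ge S_0$ let
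\[
f_S:=\zeta(Sr)f,\qquad e_S:=f_{2S}-f_S .
\]
A function $w$ supported in the half-discs splits as $w=w^{\rm deg}+w^{\rm sim}$, according to whether the saddle is degenerate or simple. Near degenerate saddles,
\begin{equation}\label{eq:loc}
|\nabla^jf|\lesssim r^{a-b-j},\qquad|\nabla^j(f\tau)|\lesssim r^{-1-b-j}\qquad(j=0,1).
\end{equation}
Near simple saddles the same bounds hold with $a$ and $b$ replaced by $0$. They hold for $f_S$ as well, uniformly in $S$. Therefore
\begin{equation}\label{eq:loc2}
\int_0^1|\partial_x^j(f_S\tau)|\,dy\lesssim\max\{\Delta(x),1/S\}^{-b-j}\qquad(j=0,1),
\end{equation}
including the case $f_\infty=f$. By \eqref{eq:sum},
\begin{equation}\label{eq:der}
\int_\Gamma|\partial_x(f_S\tau)|\,dy\lesssim S^{1+b+\vep}\quad\text{if }|\Gamma|\lesssim S .
\end{equation}

After truncation, the $L^1$ bound on Birkhoff integrals becomes a uniform bound.

\begin{lemma}\label{lem:sup}
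For every $\vep>0$, if $|\Gamma|\lesssim S$ then
\[
\Big|\int_\Gamma f_S\tau\,dy\Big|\lesssim S^\vep\big(|\Gamma|^\beta+S^b\big).
\]
\end{lemma}

\begin{proof}
For real $n\ge S_0$ let $N(n):=\sup_{|\Gamma|\le n}|\int_\Gamma f_n\tau\,dy|$. By \eqref{eq:count} and \eqref{eq:loc2},
\begin{equation}\label{eq:comp}
\int_\Gamma|f_S-f_n|\tau\,dy\lesssim S^{b+\vep}\quad\text{if }|\Gamma|\le n\le S .
\end{equation}
So it suffices to prove $N(n)\lesssim n^{\beta+3\delta}$ for $0<\delta<(1-a)/4$. Let $\vep=\delta/10$ and let $n$ be large.

A segment of height at most $n$ splits into at most two pieces, each lying over one tower from (D1). Write such a piece as $\Gamma=\{x\}\times[y_1,y_2]$, with $x$ in the base $J$. Let $J'$ be the middle third of $J$, and put $\Gamma_{x'}:=\{x'\}\times[y_1,y_2]$ for $x'\in J'$. Along $\Gamma_{x'}$ we have $\Delta\gtrsim n^{-1-\vep}$. From \eqref{eq:count}, \eqref{eq:loc2} and \eqref{eq:der} we get
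\begin{equation}\label{eq:move}
\Big|\int_\Gamma f_n\tau\,dy-\int_{\Gamma_{x'}}f_n\tau\,dy\Big|+\int_{\Gamma_{x'}}|f-f_n|\tau\,dy\lesssim n^{b+2\vep}.
\end{equation}
By \eqref{eq:tau2} and \eqref{eq:sum}, the durations of the segments $\Gamma_{x'}$ are $s_0+O(n^{a+2\vep})$ for some $s_0\lesssim n^{1+\vep}$. Likewise, their subsegments of height at most $n^{1-2\delta}$ have duration $o(n^{1-\delta})$.

If $s_0\le n^{1-\delta}$, then $|\Gamma|\lesssim n^{1-\delta}$ and \eqref{eq:comp} applies. Otherwise $|\Gamma|>n^{1-2\delta}$, and we put
\[
s:=s_0-n^{1-\delta},\qquad E:=J'\times[y_1,y_1+n^{1-2\delta}].
\]
For $p\in E$, the orbit of $p$ up to time $s$ is contained in some $\Gamma_{x'}$. It covers all of $\Gamma_{x'}$ except two segments of height $O(n^{1-\delta})$. By \eqref{eq:comp} and \eqref{eq:move},
\[
\Big|\int_\Gamma f_n\tau\,dy\Big|\le\Big|\int_0^sf(\psi_up)\,du\Big|+2N(Cn^{1-\delta})+Cn^{b+2\vep}.
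\]
Average over $p\in E$, using $\mu(E)\gtrsim n^{-2\delta-\vep}$ and $\|\int_0^sf\circ\psi_u\,du\|_1\lesssim n^{\beta+3\vep}$. In both cases we arrive at
\[
N(n)\le Cn^{\beta+3\delta}+4N(Cn^{1-\delta}).
\]
The function $N$ is locally bounded, and $4(Cn^{1-\delta})^{\beta+3\delta}\le\frac12n^{\beta+3\delta}$ for large $n$. The claim follows by induction.
\end{proof}

Let $A_Sw:=\frac1S\int_0^Sw\circ\psi_s\,ds$. By Lemma~\ref{lem:sup},
\begin{equation}\label{eq:bulk}
\|A_Sf_S\|_\infty\lesssim S^{\beta-1+\vep}.
\end{equation}

\begin{lemma}\label{lem:edge}
If $b>1/2$, then $\|A_S(f-f_S)\|_2^2\lesssim S^{-\theta/a}$. If $b\le1/2$, then $\|A_S(f-f_S)\|_2^2\lesssim S^{-1+\vep}$.
\end{lemma}

\begin{proof}
We have $f-f_S=\sum e_R$ over $R=2^jS$, $j\ge0$. We use the inequality $\|A_Sw\|_2^2\le\|w\|_1\|A_Sw\|_\infty$. By \eqref{eq:loc} and \eqref{eq:count},
\[
\|e_R^{\rm deg}\|_1\lesssim R^{b-1},\qquad\|A_Se_R^{\rm deg}\|_\infty\lesssim\min\Big\{R^{b-a},\ \frac{R^b}{S}\Big(1+\frac{S^{1+\vep}}{R}\Big)\Big\}.
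\]
Hence
\[
\|A_Se_R^{\rm deg}\|_2^2\lesssim\min\{R^{-\theta},R^{2b-1}/S\}+S^\vep R^{2b-2}.
\]
In the same way $\|A_Se_R^{\rm sim}\|_2^2\lesssim S^{\vep-1}/R$. Now sum the square roots over $R$. If $b>1/2$, the minimum decays geometrically on both sides of $R=S^{1/a}$, where it equals $S^{-\theta/a}$. The other terms are smaller for small $\vep$, since $2-2b>\theta/a$ by \eqref{eq:alg}. If $b\le1/2$, the minimum contributes $O(S^{-1/2}\log S)$ and the other terms contribute $O(S^{(\vep-1)/2})$.
\end{proof}

\section{Shear and upper bounds for correlations}\label{sec:up}

Fix a small $\vep>0$ and let $t$ be large. In this section $A\lessapprox B$ means $A\lesssim t^{C\vep}B$ with an absolute constant $C$. Choose $\rho\in[t^{-1+\vep},2t^{-1+\vep}]$ such that $S_1:=1/\rho$ is a power of two.

\subsection{Convexity of the duration}

\begin{lemma}\label{lem:convex}
Suppose that $\Gamma$ has height at most $t/\tau_0$ and duration at least $t/2$, and that $r\ge\rho$ at both its ends. Then, for large $t$,
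\[
\int_\Gamma\tau_{xx}\,dy\ge2t^{2+a-\vep},\qquad\int_\Gamma|\tau_x|\,dy\lesssim t^{-\vep/4}\rho\int_\Gamma\tau_{xx}\,dy .
\]
\end{lemma}

\begin{proof}
Let $\vep'=\vep/10$ and $\Lambda:=\sum_\pi d_\pi^{-2-a_\pi}$, and let $n$ be as in Lemma~\ref{lem:pass}. We claim that $\Lambda\gtrsim t^{2+a-6\vep'}$.

If $n\ge t^{1-\vep'}$, then (D2) provides a passage with $a_\pi=a$ and $d_\pi\lesssim t^{-(1-\vep')^2}$, which gives the claim. Let $n<t^{1-\vep'}$. By \eqref{eq:sum}, the passages with $d_\pi\ge1/t$ contribute $o(t)$ to \eqref{eq:p0}, and so does $n+\rho^{-a}$. By \eqref{eq:count} there are $O(1)$ other passages, so one of them has $d_\pi^{-a'_\pi}\gtrsim t$. As $2+a_\pi\ge3a'_\pi$, we get $\Lambda\gtrsim t^3$.

Since $n+\rho^{-2-a}\lesssim t^{2+a-2\vep}$, the claim and \eqref{eq:p2} give $\int_\Gamma\tau_{xx}\,dy\gtrsim\Lambda$. The first inequality follows.

Put $\ell:=t^{-\vep/4}\rho$. In \eqref{eq:p1}, the passages with $d_\pi\le\ell$ contribute at most $\ell\Lambda$. By \eqref{eq:sum}, all other terms add up to $O(t^{1+a+\vep'})$, which is $O(\ell\Lambda)$ by the claim.
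\end{proof}

\subsection{Correlations of coboundaries}
Cut $I$ along a regular grid of mesh in $[1/(2t),1/t]$. Cut it further so that each resulting open interval $J$ is mapped by $T^i$, $|i|\le t/\tau_0+t+3$, onto an interval disjoint from $End(T)$. The additional cut points lie on boundedly many orbits of length $O(t)$. By \eqref{eq:count}, the resulting partition $\mathcal J$ satisfies
\begin{equation}\label{eq:part}
\#\{J\in\mathcal J:J\cap E\ne\emptyset\}\lessapprox t|E|\quad\text{for every interval $E$ with }|E|\ge1/t .
\end{equation}

Call a function on $M'$ \emph{regular} if it is smooth on every strip $J\times\{|y|\le t/\tau_0+2\}$, $J\in\mathcal J$. For a regular $v$ put
\[
\|v\|_*:=\frac1t\sum_{J\in\mathcal J}\int_0^1\sup_{x\in J}\big(|v\tau|+\rho|\partial_x(v\tau)|\big)\,dy\ \ge\ \|v\|_1 .
\]

\begin{proposition}\label{prop:osc}
Let $u$, $v_1=Xu$ and $v_2$ be regular, and let $v_1,v_2$ vanish on $\{r<3\rho\}$. If $|v_1|\le A$ and $|u|+\rho|u_x|\le U$, then
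\[
|\langle v_1\circ\psi_{\pm t},v_2\rangle|\lessapprox t^{-a/2}\sqrt{AU}\,\|v_2\|_* .
\]
\end{proposition}

\begin{proof}
The two signs are symmetric, so we take $+t$. Fix $J\in\mathcal J$ and $y_0\in[0,1)$ such that $w:=(v_2\tau)(\cdot,y_0)$ does not vanish identically on $J$. As $|J|\le\rho$, we have $r\ge\rho$ on $J\times\{y_0\}$. Put $\Theta(x,y):=\int_{y_0}^y\tau(x,s)\,ds$ and define $Y(x)$ by $\Theta(x,Y(x))=t$. Then $\psi_t(x,y_0)=(x,Y(x))$. It suffices to prove
\begin{equation}\label{eq:arc}
\Big|\int_Jv_1(x,Y(x))\,w(x)\,dx\Big|\lessapprox t^{-1-a/2}\sqrt{AU}\,W,\qquad W:=\sup_J(|w|+\rho|w'|).
\end{equation}

Whenever $P\in\Sigma$ lies in the rectangle over $T^iJ$ and $\dist(x_P,T^iJ)<\rho$, remove the band $|y-i-y_P|<\rho$ from $[y_0,y_0+t/\tau_0]$. By \eqref{eq:count} there are $\lessapprox1$ such bands. Over $J$ we have $r<3\rho$, hence $v_1=0$, in the bands, and $r\ge\rho$ outside them.

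Let $y$ lie outside the bands. By Lemma~\ref{lem:convex}, $\Theta(\cdot,y)$ has positive second derivative wherever it is at least $t/2$, so it has no local maximum there. Therefore
\[
\{Y\ge y\}=\{\Theta(\cdot,y)\le t\}\quad\text{and}\quad\{Y>y\}=\{\Theta(\cdot,y)<t\}
\]
are intervals. Thus the set of $x\in J$ with $Y(x)$ outside the bands is a union of $\lessapprox1$ intervals. It is enough to bound the integral over one of them.

On such an interval let $\Psi(x):=\Theta_x(x,Y(x))$. Then $Y'=-\Psi/\tau$. Since $|\tau_x/\tau|\lesssim1/\rho$, Lemma~\ref{lem:convex} gives
\[
\Psi'=\Theta_{xx}-\Psi\,\tau_x/\tau\ge\tfrac12\Theta_{xx}\ge\Lambda_0:=t^{2+a-\vep}.
\]
For $\lambda>0$, the set $\{|\Psi|\le\lambda\}$ therefore contributes at most $2AW\lambda/\Lambda_0$. Its complement consists of at most two intervals. As $u_y=\tau v_1$, on each of them
\[
v_1(x,Y(x))=\frac1{\Psi(x)}\Big(u_x(x,Y(x))-\frac{d}{dx}u(x,Y(x))\Big).
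\]
The first term contributes at most $|J|\,WU/(\rho\lambda)\le WU/\lambda$. Since $\Psi$ is monotone, both the supremum and the variation of $w/\Psi$ are $O(W/\lambda)$. So the second term contributes $O(WU/\lambda)$ after integration by parts. The choice $\lambda=(U\Lambda_0/A)^{1/2}$ gives \eqref{eq:arc}.
\end{proof}

\subsection{Dyadic decomposition of observables}

\begin{proposition}\label{prop:up}
For all observables $f,h$ we have $|C_{f,h}(t)|\lessapprox t^{-(\gamma_0(f)+\gamma_0(h))/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the pieces.}
Let $\chi$ be a smooth bump on $(0,1)$ with integral $1$, supported so close to $0$ that $\tau=1$ and $r=r_0$ there. For a function $w$, an integer $S$ and $0\le y\le1$ define
\[
\Pi_Sw(x,y):=\chi(y)\,\frac{\varphi_w^{(S)}(x)}{S},\qquad
u(x,y):=\int_0^y(w-\Pi_Sw)\tau\,ds-\frac1S\sum_{0\le i<S}\varphi_w^{(i)}(x).
\]
Since $\varphi^{(i)}\circ T-\varphi^{(i)}=\varphi\circ T^i-\varphi$, we have $u(x,1)=u(Tx,0)$. Hence $w-\Pi_Sw=Xu$. Moreover, for $j=0,1$,
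\begin{equation}\label{eq:transfer}
|\partial_x^ju|+S\,|\partial_x^j\Pi_Sw|\lesssim\sup_{|\Gamma|\le S}\Big|\int_\Gamma\partial_x^j(w\tau)\,dy\Big| .
\end{equation}
Summing over powers of two, we have the telescoping identity
\begin{multline*}
f=(f_{S_0}-\Pi_{S_0}f_{S_0})+\sum_{S_0\le S<S_1}\big[(e_S-\Pi_{2S}e_S)+(\Pi_Sf_S-\Pi_{2S}f_S)\big]\\
+\Pi_{S_1}f_{S_1}+(f-f_{S_1}).
\end{multline*}
Thus $f$ is a sum of $O(\log t)$ pieces $v$. To each we attach three numbers:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|ccc}
&v&A&U&L\\ \hline
1&f_{S_0}-\Pi_{S_0}f_{S_0}&1&1&1\\
2&e_S^{\rm deg}-\Pi_{2S}e_S^{\rm deg}&S^{b-a}&S^b&S^{b-1}\\
3&e_S^{\rm sim}-\Pi_{2S}e_S^{\rm sim}&1&1&S^{-1}\\
4&\Pi_Sf_S-\Pi_{2S}f_S&S^{\beta-1}&S^\beta&S^{\beta-1}\\
5&\Pi_{S_1}f_{S_1}&t^{\beta-1}&\infty&t^{\beta-1}\\
6&(f-f_{S_1})^{\rm deg}&t^{b-a}&\infty&t^{b-1}\\
7&(f-f_{S_1})^{\rm sim}&1&\infty&t^{a/2-1}
\end{array}
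\]
We claim the following.
\begin{itemize}
\item[(a)] In all rows, $|v|\lessapprox A$ and $\|v\|_1\lessapprox L$.
\item[(b)] In rows 1--5, $v$ is regular, vanishes on $\{r<3\rho\}$, and $\|v\|_*\lessapprox L$.
\item[(c)] In rows 1--4, $v=Xu$ with $u$ regular and $|u|+\rho|u_x|\lessapprox U$.
\item[(d)] In rows 6--7, $\|v\|_1\|Xv\|_1\lessapprox t^{-a}L^2$.
\end{itemize}

Consider the supremum in \eqref{eq:transfer}, taken over $|\Gamma|\le2S$. By \eqref{eq:loc} and \eqref{eq:count}, it is $\lessapprox S^{b+j}$ for $w=e_S^{\rm deg}$ and $\lessapprox S^j$ for $w=e_S^{\rm sim}$. By Lemma~\ref{lem:sup} and \eqref{eq:der}, it is $\lessapprox S^{\beta+j}$ for $w=f_S$. As $\rho S\le1$, this gives (c) and the required bounds for all terms containing $\Pi$.

The function $e_S$ is supported in half-discs of radius $4/S$, which lie over $\lessapprox t/S$ intervals of $\mathcal J$ by \eqref{eq:part}. So \eqref{eq:loc} gives $|e_S^{\rm deg}|\lesssim S^{b-a}$ and $\|e_S^{\rm deg}\|_*\lessapprox S^{b-1}$, and similarly for $e_S^{\rm sim}$.

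Finally, $\|Xv\|_1=\iint|v_y|\,dx\,dy$. By \eqref{eq:loc}, in row 6 we have $|v|\lesssim\rho^{a-b}$, $\|v\|_1\lesssim\rho^{1-b}$ and $\|Xv\|_1\lesssim\rho^{1+a-b}$. In row 7 the corresponding bounds are $1$, $\rho$ and $\rho$. This proves (a)--(d).

\smallskip
\emph{Step 2: pairs of pieces.}
Put $B:=\min\{A,t^{-a/2}\sqrt{AU}\}$. We claim that any pieces $v_1,v_2$ of $f$ or $h$ satisfy
\begin{equation}\label{eq:pair}
|\langle v_1\circ\psi_{\pm t},v_2\rangle|\lessapprox B_1L_2 .
\end{equation}
The left side is $\lessapprox A_1\|v_2\|_1$, so we may assume that $v_1=Xu$ is in rows 1--4. If $v_2$ is in rows 1--5, apply Proposition~\ref{prop:osc}. If $v_2$ is in rows 6--7, integration by parts along the flow gives the bound $U_1\|Xv_2\|_1$. Its geometric mean with $A_1\|v_2\|_1$ is $\lessapprox t^{-a/2}\sqrt{A_1U_1}L_2$, by (d).

By invariance of $\mu$, we may also apply \eqref{eq:pair} with the two pieces exchanged. The geometric mean of the two bounds is
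\[
|\langle v_1\circ\psi_t,v_2\rangle|\lessapprox\sqrt{B_1L_1}\,\sqrt{B_2L_2}.
\]

\emph{Step 3: the exponents.}
It remains to check that $BL\le t^{-\gamma_0(f)}$ for every piece of $f$. Recall that $1\le S\le t$. In rows 1, 3 and 7 we have $BL\le t^{-a/2}$. In rows 2 and 4 we have, respectively,
\begin{gather*}
BL\le t^{-a/2}S^{a/2-\theta}\le\max\{t^{-a/2},t^{-\theta}\},\\
BL=S^{2\beta-2}\min\{1,(S/t^a)^{1/2}\}\le\max\{t^{-a/2},t^{-2a(1-\beta)}\}.
\end{gather*}
In row 5 we have $BL\le t^{-2a(1-\beta)}$, and in row 6 we have $BL=t^{-\theta}$. By \eqref{eq:alg}, $2a(1-b)\ge\min\{a,\theta\}$. Hence $\min\{a/2,\theta,2a(1-\beta)\}=\gamma_0(f)$.
\end{proof}

\section{Rigid towers and lower bounds for correlations}\label{sec:low}

Put $w_S:=A_Sf$. The number $\langle w_S\circ\psi_t,w_S\rangle$ is an average of $C_{f,f}$ over $[t-S,t+S]$. So it suffices to bound its modulus from below at suitable times $t\gg S$.

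Consider a $\delta$-rigid tower with $\delta\le1/10$, base $J$, height $q$ and displacement $\eta$. Since the gaps are short, $|J|\asymp1/q$ with constants independent of $\delta$. The \emph{position} of $x\in J$ is its distance from the left end of $J$ divided by $|J|$. For $x\in J$ and $0\le y\le q$ put
\[
\Theta(x,y):=\int_0^y\tau(x,s)\,ds,\qquad G(x):=\Theta(x,q)\ge\tau_0q .
\]
The points $T^ix$, $0\le i<q$, are $|J|$-separated. If the position of $x$ lies in $[\kappa,1-\kappa]$, they satisfy $\Delta\ge\kappa|J|$, and \eqref{eq:tau2} gives
\begin{equation}\label{eq:Theta}
|\partial_x^j\Theta(x,y)|\le C_\kappa\,q^{a+j}\qquad(j=1,2).
\end{equation}
If $x,x+\eta\in J$, the flow takes $(x,y)$ to $(x+\eta,y)$ in time
\begin{equation}\label{eq:ret}
G(x)+\Theta(x+\eta,y)-\Theta(x,y).
\end{equation}

\subsection{The Kontsevich--Zorich exponents}

\begin{proposition}\label{prop:KZ}
Let $\nu:=\nu(f)>b$. Suppose that along a sequence $S\to\infty$ we have $\|w_S\|_2\ge S^{\nu-1-o(1)}$ and $\|A_S(f-f_S)\|_2=o(\|w_S\|_2)$. Then
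\[
\limsup_{t\to\infty}\frac{\log|C_{f,f}(t)|}{\log t}\ge-2a(1-\nu).
\]
\end{proposition}

\begin{proof}
Let $S$ run through the sequence and put $v:=A_Sf_S$. Call a quantity \emph{negligible} if it is $O(S^{\nu-1-c})$ for some $c>0$. Negligible quantities are $o(\|v\|_2)$. Fix a small $\delta$ and $0<\vep_1<(1-a)/4$. By (D3), for large $S$ there is a $\delta$-rigid tower with
\[
S^{1-2\vep_1}\le q^a\le S^{1-\vep_1}.
\]
In particular $q\ge S^{1+c}$ for some $c>0$. By Lemma~\ref{lem:sup},
\begin{equation}\label{eq:short}
\frac1S\int_\Gamma f_S\tau\,dy\ \text{ is negligible if $\Gamma$ has duration }O(q^a).
\end{equation}

\emph{Horizontal oscillation of $v$.}
Attach each gap to an adjacent floor. This partitions $I$ into intervals $E$ of length at most $2|J|$. Call $E$ \emph{good} if the sets $T^iE$, $0\le i\le S/\tau_0+2$, are intervals on which $\Delta\ge2|J|$.

Every point of a bad interval enters $\{\Delta\le4|J|\}$ within $O(S)$ steps. So the bad intervals have total length $O(S/q)$. As $\varphi_1\lesssim\Delta^{-a}$, the region over them has measure $O((S/q)^{1-a})$. By \eqref{eq:bulk}, the $L^2$ norm of $v$ on this region is negligible.

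Let $E$ be good and $p,p'\in E\times\{y\}$ with $0\le y<1$. By \eqref{eq:tau2}, $\tau(p)\le C\tau(p')$ with $C$ independent of $\delta$. Follow both points up to the level reached by $p$ at time $S$. By \eqref{eq:tau2} and \eqref{eq:sum}, the two durations differ by $O(q^a)$. By \eqref{eq:der}, the two integrals of $f_S$ differ by $O(S^{1+b+\vep}/q)=O(S^b)$. Together with \eqref{eq:short}, this shows that
\begin{equation}\label{eq:hor}
v(p)-v(p')\ \text{ is negligible.}
\end{equation}

\emph{The return.}
Let $J'\subset J$ be the set of points with position in $[2\delta,1-2\delta]$. Let $\mathcal R$ be the region over those intervals $T^iJ'$, $0\le i<q$, which lie in good intervals. It misses a proportion at most $6\delta$ of each good $E$. By \eqref{eq:hor} and the comparability of $\tau$,
\[
\int_{M'\setminus\mathcal R}v^2\,d\mu\le(C\delta+o(1))\|v\|_2^2,
\]
with $C$ independent of $\delta$.

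Let $t_0$ be the value of $G$ at the midpoint of $J$. By \eqref{eq:Theta} and \eqref{eq:ret}, each $p\in\mathcal R$ returns to its own horizontal segment $E\times\{y\}$ at time $t_0+O_\delta(q^a)$. By \eqref{eq:short} and \eqref{eq:hor}, $v\circ\psi_{t_0}-v$ is negligible on $\mathcal R$. Using the Cauchy--Schwarz inequality off $\mathcal R$, we get
\[
\langle v\circ\psi_{t_0},v\rangle\ge\big(1-C\delta-\sqrt{C\delta}-o(1)\big)\|v\|_2^2 .
\]
Since $\|w_S-v\|_2=o(\|w_S\|_2)$, for small $\delta$ and large $S$ it follows that
\[
\langle w_S\circ\psi_{t_0},w_S\rangle\ge\tfrac12\|w_S\|_2^2\ge q^{-2a(1-\nu)/(1-2\vep_1)-o(1)} .
\]
As $t_0-S\gtrsim q$ and $\vep_1$ is arbitrarily small, the proposition follows.
\end{proof}

\subsection{The singular exponents}

\begin{proposition}\label{prop:sing}
Suppose that $k:=k(f)<m-2$ is attained at a saddle $\sigma$ of multiplicity $m$, and that $\|w_S\|_2^2\lesssim S^{-\theta/a}$ for all $S\ge1$. Then $\limsup_{t\to\infty}t^\theta|C_{f,f}(t)|>0$.
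\end{proposition}

\begin{proof}
Fix a large integer $K$, put $\delta:=K^{-2}$, and take a $\delta$-rigid tower of large height $q$. All constants below are independent of $K$ and $q$.

\emph{A critical point of $G$.}
By Lemma~\ref{lem:coord}(c), $\sigma$ corresponds to a point $P$ on a left side. Since the gaps are short, some floor $T^{i_0}J$ has its left end in $[x_P,x_P+\delta|J|]$.

Apply \eqref{eq:p2} to a single return and integrate in $x$ from the midpoint of $I_\alpha$. This shows that $\varphi_1'\le C$ on the left half of every $I_\alpha$, and that $\varphi_1'(x)\le C-c(x-x_P)^{-1-a}$ just to the right of $x_P$. If $x\in J$ has position $\kappa\le1/2$, then those $T^ix$ which lie in right halves are $|J|$-separated and satisfy $\Delta\ge|J|/2$. Hence
\[
G'(x)\le Cq^{1+a}-c\,(\kappa+\delta)^{-1-a}q^{1+a}.
\]
So there is a constant $\kappa_0>0$ such that $G'<0$ at position $\kappa_0$, provided $\delta\le\kappa_0$. Using a point on a right side, we may also assume that $G'>0$ at position $1-\kappa_0$. Thus $G'(x_*)=0$ for some $x_*$ with position in $[\kappa_0,1-\kappa_0]$. Put $t_0:=G(x_*)$.

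\emph{A cone on which $f$ has constant sign.}
Near $\sigma$ we have $f=Q(z)+O(|z|^{k+1})$, where $Q$ is a non-zero real homogeneous polynomial of degree $k$. It vanishes on finitely many rays. Write $(\xi_1,\xi_2):=(x-x_P,y-y_P)$ near $P$. Replacing $f$ by $-f$ if necessary, we find $c_0\in\R$ and $c_1>0$ such that, near $P$,
\[
f\gtrsim\xi_1^{k/m}\quad\text{and}\quad\tau\asymp\xi_1^{-1-a}\quad\text{on }\ \mathcal C:=\{|\xi_2/\xi_1-c_0|\le c_1\}.
\]
Let $d:=T^{i_0}x_*-x_P\asymp1/q$. There is a constant $c_2>0$ such that each point of
\[
\mathcal C':=\{d/2\le\xi_1\le2d,\ |\xi_2/\xi_1-c_0|\le c_1/2\}
\]
stays in $\mathcal C$ for all times of modulus at most $2S$, where $S:=c_2q^a$.

\emph{Returns to the cone.}
Let $\omega:=c_3K^{-1/2}$ with a small constant $c_3$, and let
\[
\mathcal R:=\{|\xi_1-d|\le\omega|J|,\ |\xi_2/d-c_0|\le c_1/4\},\qquad\mu(\mathcal R)\asymp\omega q^{a-1}.
\]
Write $p\in\mathcal R$ as $(x,y)$ with $x\in J$ and $0\le y\le q$, and let $0\le j<K$. For large $K$ we have $K\delta\le\omega$, so $|x+j\eta-x_*|\le2\omega|J|$ and $(x+j\eta,y)\in\mathcal C'$. Since $G'(x_*)=0$, \eqref{eq:Theta} gives $|G(x+j\eta)-t_0|\le C\omega^2q^a$. By \eqref{eq:ret} and \eqref{eq:Theta}, the point $p$ reaches $(x+j\eta,y)$ at a time which differs from $jt_0$ by at most
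\[
CK(\omega^2+\delta)q^a=C(c_3^2+K^{-1})q^a .
\]
Fix $c_3$ so that this is at most $S$ for large $K$. Then $\psi_{jt_0+s}p\in\mathcal C$ for $0\le s\le S$, and therefore $w_S(\psi_{jt_0}p)\gtrsim q^{-k/m}$.

As $1-a+2k/m=\theta$, integrating over $\mathcal R$ and expanding the square gives
\[
cK^{-1/2}q^{-\theta}\le\Big\|\frac1K\sum_{0\le j<K}w_S\circ\psi_{jt_0}\Big\|_2^2\le\frac{\|w_S\|_2^2}{K}+\max_{1\le j<K}|\langle w_S\circ\psi_{jt_0},w_S\rangle| .
\]
By hypothesis $\|w_S\|_2^2\le Cq^{-\theta}$. Fix $K$ so large that $C/K\le\frac c2K^{-1/2}$. Then $|C_{f,f}(t)|\ge\frac c2K^{-1/2}q^{-\theta}$ for some $t\ge t_0-S\gtrsim q$. Letting $q\to\infty$ completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorems~\ref{thm:FK} and~\ref{thm:TDC}, our standing assumptions hold for almost every flow.

\smallskip
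\emph{Part I: Upper bounds.} Statement (i) is Proposition~\ref{prop:up}, since $\vep$ is arbitrary. It also gives the reverse of \eqref{eq:B} when $\gamma_*(f)\le a/2$. It remains to prove \eqref{eq:B}. Write $\nu=\nu(f)$. Since $\gamma_*(f)<a$, we have $\gamma_*(f)=\min\{2a(1-\nu),\theta\}$.

\smallskip
\emph{Part II: The case $2a(1-\nu)<\theta$.} Here $\nu>1/2$. Also $\nu>b$: this is clear if $b\le1/2$, and otherwise $\theta<2a(1-b)$ by \eqref{eq:alg}. So Theorem~\ref{thm:FK} gives $\|w_S\|_2\gtrsim\|w_S\|_1\ge S^{\nu-1-o(1)}$ along a sequence. By Lemma~\ref{lem:edge}, $\|A_S(f-f_S)\|_2\lesssim S^{\nu-1-c}$ for some $c>0$. Proposition~\ref{prop:KZ} now gives \eqref{eq:B}.

\smallskip
\emph{Part III: The case $\theta\le2a(1-\nu)$.} Here $\theta<a$, so $b>1/2$ and $k(f)<m-2$. By \eqref{eq:alg}, $\theta<2a(1-b)$, and hence $\theta\le2a(1-\beta)$. If $S^{\theta/a}\|w_S\|_2^2$ is bounded, apply Proposition~\ref{prop:sing}.

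Otherwise $S^{\theta/a}\|w_S\|_2^2\to\infty$ along a sequence. Along it, Lemma~\ref{lem:edge} gives $\|A_S(f-f_S)\|_2=o(\|w_S\|_2)$. Comparing with \eqref{eq:bulk}, we get $2a(1-\beta)=\theta$. Therefore $\beta=\nu>b$ and $\|w_S\|_2\ge S^{\nu-1}$ for large $S$ in the sequence. Proposition~\ref{prop:KZ} again gives \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Every observable has $\nu(f)\le\nu_2$ and $k(f)\ge0$, so \eqref{eq:A} follows from Theorem~\ref{thm:B}(i).

If $m\ge5$, take an observable which does not vanish at a saddle of multiplicity $m$. Then $\gamma_*(f)\le2/m<a$, and Theorem~\ref{thm:B}(ii) gives $\gamma\le2/m$.

If $g\ge2$, take $f=F_2$ from Theorem~\ref{thm:FK}. Its Birkhoff integrals have growth exponent $\nu_2\in(0,1)$, and it vanishes near the saddles. So it has zero mean, $\nu(f)=\nu_2>b$, and $f_S=f$ for large $S$. Proposition~\ref{prop:KZ} gives $\gamma\le2a(1-\nu_2)$.

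Finally, $2/m\le a/2$ if and only if $m\ge6$, and $2a(1-\nu_2)\le a/2$ if and only if $\nu_2\ge3/4$. In either case the bounds coincide and give \eqref{eq:exact}.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:TDC}}\label{sec:app}

We use the following standard facts on the Zorich acceleration of Rauzy--Veech induction, see \cite{Zo,Vi}. Step $k$ splits $I$ into towers over the exchanged subintervals of an interval $I^{(k)}$. On each Rauzy class the renormalization has an ergodic invariant probability measure equivalent to the Lebesgue measure. If $h_k$ is the largest height at step $k$, then almost surely $\frac1k\log h_k$ has a positive finite limit.

By the ergodic theorem, almost every orbit visits a given set of positive measure at times $k_j$ with $k_{j+1}/k_j\to1$. Hence
\begin{equation}\label{eq:dense}
\log h_{k_{j+1}}/\log h_{k_j}\to1 .
\end{equation}

A \emph{positive block} is a finite sequence of steps whose matrix has positive entries. Fix two positive blocks which occur consecutively with positive probability. Constants below depend on them.

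At a step $k_j$ between the two blocks, all heights are comparable because of the first block, and all lengths are comparable because of the second. So the heights are $\asymp h_{k_j}$ and the floors have length $\asymp1/h_{k_j}$. With \eqref{eq:dense}, this gives (D1).

After the second block, every tower has height $O(h_{k_j})$ and runs through all floors of step $k_j$. Hence every orbit of length $Ch_{k_j}$ meets every interval of length $C/h_{k_j}$. With \eqref{eq:dense}, this gives (D2).

For (D3), let $\delta'>0$. Consider the steps $k$ which follow the first block and at which the next winning interval $J$ satisfies $|J|>(1-\delta')|I^{(k)}|$. This event has positive measure, because each branch of the renormalization maps onto a full half-simplex with prescribed winner. The tower over $J$ has height $q\asymp h_k$. Since $T^qJ\subset I^{(k)}$, we have $|\eta|\le\delta'|I^{(k)}|$.

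Each floor present before the block is a union of boundedly many floors of step $k$, at least one of which lies in the tower over $J$. So a gap meets at most two old floors. It therefore consists of boundedly many floors of the other towers, and has length $O(\delta'|I^{(k)}|)$. For small $\delta'$ the tower is $\delta$-rigid, and \eqref{eq:dense} gives (D3). Intersecting over a sequence $\delta\to0$ finishes the proof. \qed

\end{document}
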